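\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dbar}{\bar{\partial}}
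\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title[Universal Hodge loci]{Universal Hodge loci and local systems of geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Landesman and Litt proved that on a very general pointed curve of genus $g$, every local system of geometric origin of rank $r<2\sqrt{g+1}$ has finite monodromy. Their theorem leaves open whether the exceptional curves are dense in moduli, and whether they include all curves over number fields. We answer both questions in the negative: the closure of the exceptional set has codimension at least $g+1-\lfloor r^2/4\rfloor$. No bound on the trace field is assumed. For projective curves and rank two, the closure has dimension exactly $2g-4$. As an application, in each genus $g\geq 2$, a density-one set of hyperelliptic curves over $\Q$ carries no local system of geometric origin with rank at most three and infinite monodromy. The proof combines the geometry of the universal space of flat connections over Teichm\"uller space with a study of limits of Galois orbits.
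\end{abstract}

\maketitle

\section{Introduction}

The character variety of a surface depends only on its topology, but the set of characters that come from algebraic geometry depends on a complex structure. Let $\cT$ be the Teichm\"uller space of genus $g$ with $n$ punctures, where $2g-2+n>0$, and let $X_t$ be the punctured curve given by $t\in\cT$. A complex local system on $X_t$ is \emph{of geometric origin} if, on some dense Zariski open set $U$, it is a direct summand of $R^kf_*\C$ for a smooth proper morphism $f\colon Y\to U$. Local systems with finite monodromy have this property for every $t$. This paper concerns the set
$$
\cG_r=\left\{t\in\cT \;\middle|\;
\begin{array}{l}
X_t \text{ carries a local system of geometric origin}\\
\text{of rank at most } r \text{ with infinite monodromy}
\end{array}\right\}.
$$

Landesman and Litt \cite[Corollary 1.2.7]{LL1} proved that $\cG_r$ lies in a countable union of proper analytic subsets when $r<2\sqrt{g+1}$, and used this to disprove the density conjecture of Esnault and Kerz \cite{EK}. Some restriction on the rank is needed, because of the Kodaira--Parshin construction. Their theorem leaves two questions open.
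\begin{enumerate}
\item Is $\cG_r$ dense in $\cT$, as classical Hodge loci can be?
\item Does $\cG_r$ contain every pointed curve defined over a number field?
\end{enumerate}
As Lam points out in \cite{Lam}, curves over number fields could well behave differently from very general ones. By Belyi's theorem, each of them acquires a rank-two local system of geometric origin with infinite monodromy once enough points are removed. Lam treated the first cases. He showed that only finitely many curves of genus two carry an $\SL_2$-local system of this kind, and likewise for four-punctured spheres with unipotent local monodromy. In those cases a degree count forces the curve to be arithmetic. To our knowledge, both questions have remained open for every $g\geq3$, already in rank two.

We answer them in the whole range considered by Landesman and Litt. A subset of $\cT$ will be said to have \emph{codimension at least $c$} if it lies in a countable union of locally closed complex submanifolds of codimension at least $c$. Closures are taken in the analytic topology. The following is a special case of Theorem \ref{thm:main}.

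\begin{theorem}\label{thm:A}
The closure of $\cG_r$ has codimension at least
$$
g+1-\lfloor r^2/4\rfloor
$$
in $\cT$. In particular, there is a dense open subset of $\cM_{g,n}(\C)$, of full measure, over which every local system of geometric origin of rank less than $2\sqrt{g+1}$ has finite monodromy.
\end{theorem}

An open set contains algebraic points, and the bound on the codimension allows us to reach curves over $\Q$ as well (see Section \ref{ssec:existence}).

\begin{corollary}\label{cor:B}
\leavevmode
\begin{enumerate}
\item The pointed curves over $\Qbar$ on which every local system of geometric origin of rank less than $2\sqrt{g+1}$ has finite monodromy are dense in $\cM_{g,n}(\C)$.
\item Let $g\geq2$, and order the polynomials $f\in\Z[x]$ of degree $2g+2$ by the largest absolute value of their coefficients. For a set of $f$ of density one, every local system of geometric origin of rank at most three on the smooth projective curve $y^2=f(x)$ has finite monodromy.
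\end{enumerate}
\end{corollary}

For example, let $Y$ be an abelian scheme of relative dimension $d$ over one of the curves in (2), with an action, up to isogeny, of a number field of degree $d$. Its first cohomology is a sum of local systems of rank two, so $Y$ is isotrivial. This holds for all $d$ at once.

In rank two the estimate improves, and for projective curves it becomes exact.

\begin{theorem}\label{thm:C}
Let $\cG_2^u\subset\cG_2$ be the subset obtained by requiring the monodromy around the punctures to be unipotent. Then the closure of $\cG_2^u$ has codimension at least $g+1$. In particular it is nowhere dense, also in genus zero. If $n=0$, the closure of $\cG_2=\cG_2^u$ has dimension exactly $2g-4$.
\end{theorem}

The difficulty is that the degree of the trace field is unbounded. When it is bounded, restriction of scalars leads to integral variations of Hodge structure of bounded rank. The Hodge loci of these are locally finite, by work of Deligne \cite{De} and Simpson \cite[Section 12]{Si2}. Without such a bound we have to control the points where Hodge loci accumulate.

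Following \'Alvarez-C\'onsul, Garcia-Fernandez, Garc\'ia-Prada and Trautwein \cite{AGGT}, we treat the complex structure $J$ and the connection $D$ as simultaneous variables. In their work the space of pairs $(J,D)$ has a product complex structure, and it also has a K\"ahler Ehresmann connection whose horizontal lifts are obtained by contracting the Higgs field with the variation of $J$. Griffiths transversality is a holomorphic condition for the first structure, and its linearization can be restated as saying that the vertical projection for the second lies in a step of the Hodge filtration (Lemma \ref{lem:linear}). Using the linearized equations, we cover the non-unitary variations of Hodge structure, on all curves at once, by countably many complex analytic sets whose fibres over the space of representations are small (Proposition \ref{prop:cover}).

Suppose now that $t_j\to t$, and that each $X_{t_j}$ carries a local system as in the definition of $\cG_r$. The Galois orbits of their characters have a limit measure, which is carried by variations of Hodge structure on the single curve $X_t$. Integrality prevents this measure from concentrating on unitary characters, or on an analytic set of smaller dimension than the Zariski closure of the sequence. Hence one of our analytic sets contains, over $t$, an open piece of a variety defined over $\Q$. It then contains a representation with algebraic entries, and there are only countably many of those.

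Several ingredients have antecedents. The connection of \cite{AGGT} also appears in the work of Collier, Toulisse and Wentworth \cite{CTW} and of Hitchin \cite{Hi}, and the map $\Theta$ below is a form of the non-abelian Kodaira--Spencer map. Our estimate for its rank adapts the vector bundle arguments of Landesman and Litt \cite{LL1,LL2}, to whom the threshold $2\sqrt{g+1}$ is due. Limits of Galois orbits of algebraic integers are a classical subject (see \cite{Se}), and the auxiliary polynomial in Proposition \ref{prop:thin} is of the kind used by Bombieri and Pila \cite{BP}. The use of almost laws in Proposition \ref{prop:unitary} is taken from the proof by Chen, Hurtado and Lee \cite{CHL} of Breuillard's height gap theorem \cite{Br}. For work on the Hodge locus of a fixed representation, or of integral local systems of fixed rank, see \cite{ET,HSYZ,HZ}.

\section{Flat connections and variations of Hodge structure}

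\subsection{Character varieties}\label{ssec:char}

Let $\Sigma$ be a closed oriented surface of genus $g$, and $P=\{p_1,\dots,p_n\}\subset\Sigma$. Write $\pi=\pi_1(\Sigma\setminus P)$, and let $c_\ell\in\pi$ be a loop around $p_\ell$. A point $t\in\cT$ gives a compact Riemann surface $\bar X_t$ and the curve $X_t=\bar X_t\setminus P$. Consider the affine varieties over $\Q$
$$
\cH=\Hom(\pi,\GL_r),\qquad \cR=\cH/\!/\GL_r.
$$
The complex points of $\cR$ are the characters of rank $r$. By \cite{Pr}, finitely many of the functions $\tr\rho(\gamma)$, $\gamma\in\pi$, define a closed embedding $\cR\subset\mathbb{A}^N$, which we fix. Over the open set of irreducible characters, $\cH\to\cR$ is a principal $\mathrm{PGL}_r$-bundle, so it has sections locally in the \'etale topology. A character is \emph{unitary} if it comes from a representation in $\mathrm{U}(r)$.

\subsection{Variations of Hodge structure}

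Let $X=X_t$. By a \emph{variation} on $X$ we mean a polarized complex variation of Hodge structure. This is a flat bundle $(V,D)$ with a smooth decomposition $V=\bigoplus_pV^p$, orthogonal for a Hermitian metric called the Hodge metric, such that
$$
D=\theta+d_A+\theta^*.
$$
Here $A$ is a unitary connection preserving each $V^p$, and the \emph{Higgs field} $\theta$ is a $(1,0)$-form which maps $V^p$ to $V^{p-1}$. Multiplying the metric by $(-1)^p$ on $V^p$ gives a flat Hermitian form, the polarization. Flatness of $D$ amounts to Hitchin's equations
\begin{equation}\label{eq:hitchin}
F_A+\theta\wedge\theta^*+\theta^*\wedge\theta=0,\qquad \dbar_A\theta=0.
\end{equation}
The \emph{Hodge filtration} is $F^p=\bigoplus_{p'\geq p}V^{p'}$, and the holomorphic bundle $F^p/F^{p+1}$ is $(V^p,\dbar_A)$. If the character of $V$ is not unitary, then $\theta\neq0$.

The bundle $E=\End V$ is again a variation, with $E^q=\bigoplus_p\Hom(V^p,V^{p+q})$ and Higgs field $\ad\theta$. Writing $h^p=\rk V^p$, we set
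\begin{equation}\label{eq:m}
m(V)=\rk E^{-1}=\sum_ph^ph^{p-1}\leq\Big(\sum_{p\text{ even}}h^p\Big)\Big(\sum_{p\text{ odd}}h^p\Big)\leq\lfloor r^2/4\rfloor.
\end{equation}
We call $V$ irreducible if its monodromy is. In that case the indices with $h^p\neq0$ are consecutive, and after a shift they lie in $\{0,\dots,r-1\}$.

A section defined near a puncture, with local coordinate $z$, has \emph{slow growth} if its Hodge norm is $O(|z|^{-\epsilon})$ for every $\epsilon>0$. The next theorem is due to Schmid \cite{Sch} and Simpson \cite{Si1}. Accounts for complex variations are given in \cite{Deng,SS}.

\begin{theorem}\label{thm:schmid}
Let $V$ be a variation on $X$.
\begin{enumerate}
\item The eigenvalues of the local monodromies have modulus one. Hence $V$ has a Deligne extension $\bar V$ to $\bar X$, on which $D$ has logarithmic poles whose residues $R_\ell$ have eigenvalues in $[0,1)$.
\item The $F^p$ extend to subbundles $\bar F^p\subset\bar V$.
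\item A holomorphic section of $V$ near a puncture extends to $\bar V$ if and only if it has slow growth. The same holds for $V^p$ and $\bar V^p:=\bar F^p/\bar F^{p+1}$.
\end{enumerate}
\end{theorem}

Let $W_\ell$ be the flag in $\bar V_{p_\ell}$ whose members are the sums of the generalized eigenspaces of $R_\ell$ with eigenvalue at least $a$, for $a\in[0,1)$. Since the residue on $\End\bar V$ is $\ad R_\ell$, the Deligne extension of $E$ is
\begin{equation}\label{eq:Ebar}
\bar E=\{\xi\in\End\bar V \mid \xi(p_\ell)\text{ preserves }W_\ell\text{ for all }\ell\}.
\end{equation}

\subsection{Local systems of geometric origin}

We use geometric origin only through the following consequences of the work of Griffiths and Deligne. See \cite[Proposition 1.13]{De}, and \cite[Proposition 4.1.4 and the proof of Corollary 1.2.7]{LL1}.

\begin{theorem}\label{thm:deligne}
\leavevmode
\begin{enumerate}
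\item The local system underlying a variation is semisimple, and each of its irreducible summands underlies a variation.
\item A local system of geometric origin on $X$ is semisimple. The character of each irreducible summand takes values in the algebraic integers, and all its Galois conjugates are characters of variations on $X$.
\end{enumerate}
\end{theorem}

\section{The universal Hodge locus}

From now on we fix integers $r\geq1$ and $m\geq0$, and let the curve and the representation vary together. No arithmetic is used in this section.

\subsection{Properness over Teichm\"uller space}

\begin{definition}
The \emph{universal Hodge locus} $\cK\subset\cT\times\cR(\C)$ is the set of pairs $(t,x)$ such that $x$ is the character of a variation $V=V^0\oplus\dots\oplus V^{r-1}$ on $X_t$ with $m(V)\leq m$. Some of the $V^p$ may vanish. We write $\cK_t\subset\cR(\C)$ for its fibre over $t$.
\end{definition}

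Recall from \cite{GS} that horizontal holomorphic maps from the hyperbolic plane $\mathbb H$ to a period domain are Lipschitz, with a constant that depends only on the domain. In particular $\theta$ is bounded for the hyperbolic metric of $X$. This gives the following form of Deligne's compactness argument \cite{De}.

\begin{lemma}\label{lem:proper}
The set $\cK$ is closed, and $\cK\to\cT$ is proper.
\end{lemma}

\begin{proof}
Let $(t_j,x_j)\in\cK$ with $t_j\to t$. Choose Fuchsian uniformizations $\iota_j\colon\pi\to\mathrm{PSL}_2(\R)$ of $X_{t_j}$ converging to a uniformization $\iota$ of $X_t$. Along a subsequence the Hodge numbers are constant. The variations are then given by horizontal holomorphic maps $\Phi_j$ from $\mathbb H$ to a fixed period domain, equivariant for $\iota_j$ and for representations $\rho_j$ in the unitary group of the polarization.

This group acts transitively and properly on the domain. We may therefore assume that $\Phi_j(i)$ is a fixed point $o$. By the Lipschitz bound, a subsequence of the $\Phi_j$ converges locally uniformly to a horizontal holomorphic map $\Phi$. For each $\gamma\in\pi$, the points $\rho_j(\gamma)o=\Phi_j(\iota_j(\gamma)i)$ stay bounded. Hence a further subsequence of the $\rho_j$ converges to some $\rho$, and $\Phi$ is equivariant for $\iota$ and $\rho$. So $x_j$ converges along this subsequence to a point of $\cK_t$.
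\end{proof}

\subsection{The K\"ahler connection and Griffiths transversality}

Fix a smooth bundle $V$ on $\Sigma\setminus P$ with a filtration $F$. For a complex structure $J$ and a flat connection $D$, consider the condition
\begin{equation}\label{eq:griffiths}
D\,\Omega^0(F^p)\subset\Omega^1(F^p)+\Omega^{1,0}_J(F^{p-1})\quad\text{for all }p.
\end{equation}
It says that $F$ is holomorphic and satisfies Griffiths transversality.

Suppose that $(J,D,F)$ comes from a variation, and write $i\psi=\theta+\theta^*$. The connection $\Gamma^{\mathbb I}$ of \cite[Section 5.2]{AGGT} lifts an infinitesimal deformation $\dot J$ by keeping $A$ fixed and setting $\dot\psi=-\frac12\psi\circ J\dot J$. Its vertical projection is therefore
\begin{equation}\label{eq:Gamma}
\Gamma^{\mathbb I}(\dot J,\dot D)=\dot D+\tfrac12(\theta+\theta^*)\circ J\dot J\ \in\ \Omega^1(E).
\end{equation}
This formula makes sense in the presence of punctures. The Hodge filtration on $1$-forms has the step
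$$
F^0\Omega^1(E)=\Omega^{1,0}(E^{-1})\oplus\bigoplus_{q\geq0}\Omega^1(E^q).
$$

\begin{lemma}\label{lem:linear}
A deformation $(\dot J,\dot D)$ preserves \eqref{eq:griffiths} to first order if and only if $\Gamma^{\mathbb I}(\dot J,\dot D)\in F^0\Omega^1(E)$. In terms of the components $\dot D^q\in\Omega^1(E^q)$, this means
\begin{equation}\label{eq:linear}
\dot D^q=0\quad(q\leq-2),\qquad(\dot D^{-1})^{0,1}=-\tfrac i2\,\theta\circ\dot J.
\end{equation}
\end{lemma}

\begin{proof}
A pair $(J',D+\alpha)$ satisfies \eqref{eq:griffiths} if and only if $\alpha^q=0$ for $q\leq-2$ and
$$
(\theta+\alpha^{-1})\circ J'=i(\theta+\alpha^{-1}).
$$
Differentiating the last equation gives $\theta\circ\dot J=i\dot D^{-1}-\dot D^{-1}\circ J=2i(\dot D^{-1})^{0,1}$, which proves \eqref{eq:linear}. In \eqref{eq:Gamma}, the term containing $\theta^*$ lies in $\Omega^1(E^1)$. The term containing $\theta$ equals $\frac i2\theta\circ\dot J$, and has type $(0,1)$ because $\dot J$ anticommutes with $J$. The two formulations therefore agree.
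\end{proof}

\subsection{The kernel of the Higgs field}

Let $V$ be an irreducible variation on $X$. The bound on $\theta$ shows that $\theta(z\partial_z)$ is bounded near each puncture. By Theorem \ref{thm:schmid} for $E$, we can define subbundles
$$
N^q=\ker\big(\ad\theta\colon\bar E^q\to\bar E^{q-1}\otimes K_{\bar X}(P)\big)\subset\bar E^q,
$$
the kernel being taken in the sense of sheaves. Moreover $\theta$ is a map $T_{\bar X}(-P)\to N^{-1}$. It induces
$$
\Theta\colon T_t\cT=H^1(\bar X,T_{\bar X}(-P))\longrightarrow H^1(\bar X,N^{-1}).
$$
If $\dot J$ vanishes near $P$, then $\Theta[\dot J]$ is the Dolbeault class of $\theta\circ\dot J$, up to a non-zero constant. We estimate the rank of $\Theta$ using the well-known negativity of the kernel of a Higgs field, in the following strict form.

\begin{lemma}\label{lem:negative}
For $q<0$, every non-zero subsheaf of $N^q$ has negative degree. In particular $H^0(\bar X,N^q)=0$.
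\end{lemma}

\begin{proof}
It suffices to treat a subbundle $S\subset N^q$. Write $\theta=\vartheta\,dz$ locally on $X$. By \eqref{eq:hitchin}, for $\xi\in S$,
$$
\langle F_A(\partial_z,\partial_{\bar z})\xi,\xi\rangle=|[\vartheta,\xi]|^2-|[\vartheta^*,\xi]|^2=-|[\vartheta^*,\xi]|^2.
$$
Let $\beta\,dz$ be the second fundamental form of $S$ in $E^q$. A local holomorphic frame $s$ of $\det S$ then satisfies
\begin{equation}\label{eq:curv}
\partial_z\partial_{\bar z}\log|s|^2=\big|\ad\vartheta^*|_S\big|^2+|\beta|^2\geq0.
\end{equation}
If $s$ is a frame near a puncture, slow growth gives $\log|s|^2\leq C_\epsilon-\epsilon\log|z|$ for every $\epsilon>0$. By the maximum principle $\log|s|^2$ is bounded above, so it extends subharmonically across the puncture.

Thus $\det S$ has a singular metric on $\bar X$ with non-positive curvature current, and $\deg S\leq0$. If $\deg S=0$, both terms in \eqref{eq:curv} vanish, and $S|_X$ is preserved by $D$. The images of the endomorphisms in $S$ then span a non-zero flat subbundle of $V$. Since $q<0$, this subbundle is orthogonal to the non-zero $V^p$ of largest index. This contradicts irreducibility.
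\end{proof}

\begin{proposition}\label{prop:rank}
Let $V$ be an irreducible variation with $\theta\neq0$. Then
$$
\rk\Theta\geq g+1-m(V).
$$
If $V$ has rank two and unipotent local monodromies, then $\rk\Theta\geq g+1$.
\end{proposition}

\begin{proof}
Write $N=N^{-1}$, and let $L\subset N$ be the line subbundle generated by the image of $\theta$. By Lemma \ref{lem:negative}, $\deg L=-e$ with $e\geq1$, so $h^1(L)=g-1+e$. The map $H^1(T_{\bar X}(-P))\to H^1(L)$ is surjective, because $T_{\bar X}(-P)\to L$ has torsion cokernel. Since $H^0(N)=0$, the kernel of $H^1(L)\to H^1(N)$ is $H^0(N/L)$. Hence
\begin{equation}\label{eq:rank}
\rk\Theta=g-1+e-h^0(N/L).
\end{equation}

Let $G\subset N/L$ be the subsheaf generated by global sections. It is locally free, of rank at most $m(V)-1$. Its preimage in $N$ has degree $\deg G-e$, so $\deg G\leq e-1$ by Lemma \ref{lem:negative}. Also $G$ contains a trivial subsheaf of the same rank, with quotient of length $\deg G$. Therefore
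$$
h^0(N/L)=h^0(G)\leq\rk G+\deg G\leq m(V)+e-2,
$$
and the first claim follows from \eqref{eq:rank}.

In the second case we may write $V=V^0\oplus V^1$ with $V^0$ and $V^1$ of rank one. The residues are nilpotent, so $\deg\bar V=0$ and $\bar E=\End\bar V$. Thus $L=N=\Hom(\bar V^1,\bar V^0)$, and $e=2\deg\bar V^1$ is even. So $e\geq2$, and \eqref{eq:rank} gives $\rk\Theta\geq g+1$.
\end{proof}

\subsection{The universal space of filtered connections}

The set $\cK$ is not complex analytic, because a polarization is a real structure. We now forget the polarization and keep the filtration.

Let $\cH'$ be the complex space of tuples $(\rho,R,W)$. Here $\rho\in\cH(\C)$ and, for each $\ell$, $R_\ell$ is a matrix with $\exp(-2\pi iR_\ell)=\rho(c_\ell)$ and $W_\ell$ is an $R_\ell$-invariant flag in $\C^r$, of any type. The universal curve over $\cT\times\cH'$ carries a holomorphic bundle $\bar V$ with a relative logarithmic connection of monodromy $\rho$ and residues $R_\ell$. The $W_\ell$ define flags in its fibres at the marked points.

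Let $\cU$ be the space of tuples $(t,\rho,R,W,\bar F)$, where $\bar F$ is a filtration of $\bar V$ by subbundles on $\bar X_t$, indexed by $\{0,\dots,r\}$ and satisfying \eqref{eq:griffiths}. More precisely, $\cU$ is the disjoint union of countably many pieces. On each piece we prescribe the ranks and degrees of the $\bar F^p$, and the relative position of the flags $\bar F_{p_\ell}$ and $W_\ell$ for every $\ell$. The last condition is imposed by pulling back a $\GL_r$-orbit in a product of two flag varieties. Each piece is a locally closed subspace of a fibre product of relative Quot spaces over $\cT\times\cH'$ (see \cite{Po}). Hence $\cU$ is a second countable complex space with a holomorphic map
$$
\cU\longrightarrow\cT\times\cH(\C).
$$
By Theorem \ref{thm:schmid}, an irreducible variation on $X_t$ with monodromy $\rho$ defines a point of $\cU$ over $(t,\rho)$, where $R$ and $W$ are those of the Deligne extension.

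\begin{lemma}\label{lem:tangent}
Let $u\in\cU$ be the point defined by an irreducible variation. Then the Zariski tangent space at $u$ to the fibre of $\cU\to\cH(\C)$ maps injectively to $T_t\cT$, with image contained in $\ker\Theta$.
\end{lemma}

\begin{proof}
Take a tangent vector at $u$ along which $\rho$ is constant. No two eigenvalues of $R_\ell$ differ by a non-zero integer, so the exponential has invertible differential at $-2\pi iR_\ell$. Hence $R_\ell$ is constant to first order. So is $W_\ell$, because the spectra of $R_\ell$ on its graded pieces are pairwise disjoint.

Parametrize a neighbourhood of $t$ by Beltrami differentials supported away from $P$. The smooth bundle $\bar V$ and the connection $D$ are then fixed. The tangent vector consists of a deformation $\dot J$, vanishing near $P$, and a first-order deformation of $\bar F$. The latter is a smooth section of $\End\bar V/F^0\End\bar V$, holomorphic near $P$. On $X$ we represent it by
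$$
\xi=\sum_{q<0}\xi^q,\qquad\xi^q\in\Omega^0(E^q).
$$
The relative position of $\bar F_{p_\ell}$ and $W_\ell$ is constant, so the value of this section at $p_\ell$ is represented by an endomorphism preserving $W_\ell$. By \eqref{eq:Ebar}, the section lifts near $p_\ell$ to a holomorphic section of $\bar E$. Thus every $\xi^q$ has slow growth.

Moving $F$ by $\xi$ is gauge equivalent to fixing $F$ and taking $\dot D=D\xi$. So \eqref{eq:linear} holds with
$$
\dot D^q=[\theta,\xi^{q+1}]+d_A\xi^q+[\theta^*,\xi^{q-1}].
$$
Suppose that $\xi\neq 0$ and that the least $q$ with $\xi^q\neq0$ satisfies $q\leq-2$. The equation $\dot D^{q-1}=0$ gives $[\theta,\xi^q]=0$, and the $(0,1)$-part of $\dot D^q=0$ gives $\dbar_A\xi^q=0$. By slow growth, $\xi^q$ is a holomorphic section of $N^q$ on $\bar X$. This contradicts Lemma \ref{lem:negative}.

Hence $\xi=\xi^{-1}$, and \eqref{eq:linear} becomes
$$
[\theta,\xi]=0,\qquad\dbar_A\xi=-\tfrac i2\,\theta\circ\dot J.
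$$
Near $P$ the section $\xi$ is holomorphic and has slow growth, so it extends to a smooth section of $\bar E^{-1}$. By the first equation it lies in $N^{-1}$ outside a finite set, and hence everywhere. The second equation now gives $\Theta[\dot J]=0$. If the tangent vector maps to zero in $T_t\cT$, then $\dot J=0$ and $\xi\in H^0(N^{-1})=0$.
\end{proof}

\begin{proposition}\label{prop:cover}
There are countably many locally closed complex analytic subsets $Z_k\subset\cT\times\cH(\C)$ with the following properties.
\begin{enumerate}
\item If $\rho$ is irreducible and its character is a non-unitary point of $\cK_t$, then $(t,\rho)\in Z_k$ for some $k$.
\item For every $k$ and every $\rho\in\cH(\C)$, the set
$$
Z_k(\rho)=\{t\in\cT\mid(t,\rho)\in Z_k\}
$$
has codimension at least $g+1-m$.
\end{enumerate}
If $r=2$ and \textup{(1)} is required only when all $\rho(c_\ell)$ are unipotent, then one can achieve codimension at least $g+1$ in \textup{(2)}.
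\end{proposition}

\begin{proof}
Let $u\in\cU$ be the point defined by a variation as in (1). By Lemma \ref{lem:tangent}, the map $\cU\to\cT\times\cH(\C)$ is injective on the Zariski tangent space at $u$. It therefore embeds a neighbourhood of $u$ as a locally closed analytic subspace.

By the same lemma and Proposition \ref{prop:rank}, the fibre of $\cU\to\cH(\C)$ has dimension at most $\dim\cT-(g+1-m)$ at $u$. In the unipotent rank-two case the bound is $\dim\cT-(g+1)$. Fibre dimension is upper semicontinuous on the source, so we may shrink the neighbourhood until the bound holds at all of its points. Since $\cU$ is second countable, countably many of these neighbourhoods contain all the points $u$. We take their images as the $Z_k$.
\end{proof}

It will be essential that (2) holds for every $\rho$, whether or not it is the monodromy of a variation.

\section{Limits of Galois orbits}

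This section contains the arithmetic part of the argument. Throughout, $B\subset\mathbb{A}^N$ is a closed subvariety of dimension $d$, defined and irreducible over $\Q$. We are given points $x_j\in B(\Qbar)$, and we denote by $\mu_j$ the uniform probability measure on the Galois orbit of $x_j$. We assume the following.
\begin{enumerate}
\item[(a)] The coordinates of each $x_j$ are algebraic integers.
\item[(b)] A proper closed subset of $B$ defined over $\Q$ contains $x_j$ for only finitely many $j$.
\item[(c)] The $\mu_j$ are supported in a fixed compact set $K\subset B(\C)$, and converge weakly to a probability measure $\mu$.
\end{enumerate}

\subsection{Integral points and analytic subsets}

\begin{lemma}\label{lem:norm}
Let $f$ be a non-zero regular function on $B$, defined over $\Q$, such that every $f(x_j)$ is an algebraic integer. Then $\int\log|f|\,d\mu\geq0$.
\end{lemma}

\begin{proof}
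By (b), $f(x_j)\neq0$ for large $j$. Its norm is then a non-zero integer, so $\int\log|f|\,d\mu_j\geq0$. The same inequality holds for the continuous function $\max(\log|f|,-M)$. Let $j\to\infty$, and then $M\to\infty$.
\end{proof}

\begin{proposition}\label{prop:thin}
If $Y\subset\C^N$ is a locally closed complex analytic subset of dimension less than $d$, then $\mu(Y)=0$.
\end{proposition}

\begin{proof}
We may assume $d\geq1$. Put $k=d-1$, and let $\Delta_s\subset\C^k$ be the open polydisc of radius $s$. The set $Y$ is covered by countably many sets $Y'=\phi(\bar\Delta_{1/4})$, where $\phi\colon\Delta_1\to\C^N$ is bounded and holomorphic. It suffices to prove that $\mu(Y')=0$.

Choose $d$ of the coordinates, say $z_1,\dots,z_d$, which are algebraically independent on $B$. For an integer $\delta\geq1$, consider the polynomials in $z_1,\dots,z_d$ of degree less than $\delta$ in each variable, with integer coefficients in $[0,2^\delta)$. There are $2^{\delta^{d+1}}$ of them. Each is bounded by $C^\delta$ on $K\cup\phi(\Delta_1)$, for a constant $C\geq1$ independent of $\delta$. By Cauchy's estimates, the Taylor coefficients $b_\nu$ of its composition with $\phi$ are also bounded by $C^\delta$.

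Fix an integer $a\geq1$. There are at most $(a\delta)^k$ multi-indices with $|\nu|<a\delta$. For each of them, record which square of a grid of mesh $2^{-a\delta}$ in $\C$ contains $b_\nu$. The number of possible records is at most
$$
\big(4C^\delta2^{a\delta}\big)^{2(a\delta)^k}=\exp\big(O(\delta^d)\big)\qquad(\delta\to\infty,\ a\text{ fixed}).
$$
So for large $\delta$ two of our polynomials have the same record. Their difference $f$ has integer coefficients, is non-zero on $B$, and satisfies $|f|\leq2C^\delta$ on $K$.

The Taylor coefficients of $f\circ\phi$ satisfy $|b_\nu|\leq2\cdot2^{-a\delta}$ for $|\nu|<a\delta$, and $|b_\nu|\leq2C^\delta$ for all $\nu$. Hence $2^{-|\nu|}|b_\nu|\leq2C^\delta2^{-a\delta}$ for all $\nu$, and on $Y'$ we have
$$
|f|\leq\sum_\nu4^{-|\nu|}|b_\nu|\leq2^{k+1}C^\delta2^{-a\delta}.
$$
Lemma \ref{lem:norm} now gives
$$
0\leq\int\log|f|\,d\mu\leq\log(2^{k+1}C^\delta)-a\delta\,\mu(Y')\log2.
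$$
Dividing by $\delta$ and letting $\delta\to\infty$, we obtain $a\,\mu(Y')\log2\leq\log C$. Since $C$ does not depend on $a$, it follows that $\mu(Y')=0$.
\end{proof}

\subsection{The unitary locus}

We shall use a theorem of Thom \cite{Th}: for every $r$ and every $\epsilon>0$ there is a non-trivial word $w$ in the free group on two letters such that $\|w(u,v)-1\|\leq\epsilon$, in operator norm, for all $u,v\in\mathrm{U}(r)$.

\begin{definition}
An irreducible character $x\in\cR(\Qbar)$ is an \emph{integral Hodge character} at $t\in\cT$ if its values are algebraic integers and all its Galois conjugates lie in $\cK_t$.
\end{definition}

\begin{proposition}\label{prop:unitary}
Suppose that $B\subset\cR$, and that each $x_j$ is an integral Hodge character, at some point $t_j$, with infinite monodromy. Then the set of non-unitary characters has positive measure for $\mu$.
\end{proposition}

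\begin{proof}
Suppose not, and take the word $w$ for $\epsilon=1/(2r)$. For $\alpha,\beta,\gamma\in\pi$, consider the regular function
$$
f=\tr\rho\big(w(\alpha,\beta)\gamma\big)-\tr\rho(\gamma)
$$
on $\cR$. Its values at the $x_j$ are algebraic integers, and $|f|\leq1/2$ on unitary characters. By Lemma \ref{lem:norm}, $f$ vanishes on $B$.

Let $\rho$ be a representation over $\Qbar$ with character $x_1$. It is irreducible, so its image spans the matrix algebra. Letting $\gamma$ vary, we get $\rho(w(\alpha,\beta))=1$ for all $\alpha$ and $\beta$. Thus $\rho(\pi)$ contains no non-abelian free group, and it is virtually solvable by the Tits alternative \cite{Ti}. Its Zariski closure is reductive, by irreducibility, so the identity component is a torus. Hence $\rho$ is diagonalizable on a subgroup $\pi'\subset\pi$ of finite index.

Let $\rho'$ be any Galois conjugate of $\rho$. On the finite cover of $X_{t_1}$ defined by $\pi'$, it gives a variation which is a sum of local systems of rank one. Each of these underlies a variation by Theorem \ref{thm:deligne}, and is therefore unitary. Every element of $\pi$ has a positive power in $\pi'$, so $|\tr\rho'(\gamma)|\leq r$ for all $\gamma\in\pi$.

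The values of $x_1$ are thus algebraic integers in the number field $\Q(x_1)$, with all conjugates bounded by $r$. There are finitely many such numbers. An element of $\rho(\pi)$ is determined by the traces of its products with a basis of the matrix algebra chosen in $\rho(\pi)$. Hence $\rho(\pi)$ is finite, contrary to the hypothesis.
\end{proof}

\section{The geometric locus in Teichm\"uller space}

\subsection{Codimension of the closure}

We now apply the results on Galois orbits to the analytic sets of Proposition \ref{prop:cover}. Let $\cS_{r,m}\subset\cT$ be the set of points at which there is an integral Hodge character with infinite monodromy. Let $\cS^u\subset\cS_{2,1}$ be the subset where such a character can be chosen with unipotent local monodromies.

\begin{theorem}\label{thm:main}
The closure of $\cS_{r,m}$ has codimension at least $g+1-m$. The closure of $\cS^u$ has codimension at least $g+1$.
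\end{theorem}

\begin{proof}
Let $Z_k$ be as in Proposition \ref{prop:cover}. Since $\cH(\Qbar)$ is countable, the first assertion will follow from
\begin{equation}\label{eq:goal}
\overline{\cS_{r,m}}\subset\bigcup_k\ \bigcup_{\rho\in\cH(\Qbar)}Z_k(\rho).
\end{equation}

Let $t_j\to t$, and let $x_j$ be an integral Hodge character at $t_j$ with infinite monodromy. Among the closed subsets of $\cR$ defined over $\Q$ which contain $x_j$ for infinitely many $j$, choose a minimal one, $B$. It is irreducible over $\Q$. Let $d\geq0$ be its dimension. After discarding the terms outside $B$, conditions (a) and (b) hold.

The measure $\mu_j$ is supported in $\cK_{t_j}$. By Lemma \ref{lem:proper}, condition (c) holds along a subsequence, and the limit $\mu$ is supported in $\cK_t\cap B(\C)$.

Let $B^\circ\subset B$ be the set of smooth points which are irreducible characters. It is open, non-empty and defined over $\Q$, so its complement has dimension less than $d$. By Proposition \ref{prop:thin}, $B^\circ(\C)$ has full measure. By Proposition \ref{prop:unitary}, the set
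$$
\Omega=\{x\in\cK_t\cap B^\circ(\C)\mid x\text{ is not unitary}\}
$$
has positive measure.

The map $\cH\to\cR$ has \'etale local sections over $B^\circ$, defined over $\Qbar$. So the complex manifold $B^\circ(\C)$ is covered by countably many open sets $U$, each with a holomorphic section $\sigma\colon U\to\cH(\C)$ that takes $\Qbar$-points to $\Qbar$-points. Choose one with $\mu(\Omega\cap U)>0$. By Proposition \ref{prop:cover}(1), the set $\Omega\cap U$ is covered by the locally closed analytic sets
$$
Y_k=\{x\in U\mid(t,\sigma(x))\in Z_k\}.
$$
One of these has positive measure. By Proposition \ref{prop:thin} it has dimension $d$, and hence it contains a non-empty open subset of $U$. Algebraic points are dense in $B^\circ(\C)$, so this $Y_k$ contains a point $x\in B^\circ(\Qbar)$. Then $t\in Z_k(\sigma(x))$ with $\sigma(x)\in\cH(\Qbar)$, which proves \eqref{eq:goal}.

For $\cS^u$, note that unipotence of the local monodromies is a Zariski closed condition on characters, defined over $\Q$. By minimality it holds on all of $B$. We may therefore repeat the argument with the sets $Z_k$ given by the last part of Proposition \ref{prop:cover}.
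\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A semisimple local system with infinite monodromy has an irreducible summand with infinite monodromy. By Theorem \ref{thm:deligne} and \eqref{eq:m}, the set $\cG_r$ lies in the finite union of the sets $\cS_{r',m}$ with $r'\leq r$ and $m=\lfloor r^2/4\rfloor$. The bound on the codimension follows from Theorem \ref{thm:main}.

If $r<2\sqrt{g+1}$, this bound is positive. The closure of $\cG_r$ is then a closed set of measure zero, invariant under the mapping class group. Its complement projects to the required open subset of $\cM_{g,n}(\C)$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} applies in larger rank when the Hodge numbers are restricted. If every Galois conjugate is unitary or has Hodge numbers $(1,r-1)$ or $(r-1,1)$, we can take $m=r-1$. The corresponding locus is then nowhere dense for all $r\leq g+1$.
\end{remark}

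\subsection{Curves over number fields and sharpness}\label{ssec:existence}

It remains to draw the arithmetic consequences, and to construct a family that attains the bound in rank two.

\begin{proof}[Proof of Corollary \ref{cor:B}]
Part (1) follows from Theorem \ref{thm:A}, because $\cM_{g,n}(\Qbar)$ is dense in $\cM_{g,n}(\C)$.

For (2), take $n=0$ and $r=3$. By Theorem \ref{thm:A}, the closure of $\cG_3$ lies in a countable union of submanifolds of dimension at most $2g-2$. Let $\mathcal P\subset\C^{2g+3}$ be the set of square-free polynomials of degree $2g+2$. The map sending $f$ to the curve $y^2=f(x)$ lifts locally on $\mathcal P$ to a holomorphic map into $\cT$ of constant rank $2g-1$. The preimage of a submanifold of dimension at most $2g-2$ is therefore a locally closed analytic subset of $\mathcal P$ with empty interior. Such a set meets $\R^{2g+3}$ in a set of Lebesgue measure zero.

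Let $\mathcal E\subset\R^{2g+3}$ consist of the polynomials which are not in $\mathcal P$, together with those whose curve lies in the closure of $\cG_3$. Then $\mathcal E$ is closed, invariant under scaling, and of measure zero. Its intersection with $[-1,1]^{2g+3}$ is compact, so it has Jordan content zero. It therefore contains $o(H^{2g+3})$ points of $H^{-1}\Z^{2g+3}$ as $H\to\infty$. Rescaling by $H$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
A local system of geometric origin of rank one has finite monodromy, by Theorem \ref{thm:deligne} and Kronecker's theorem. Hence $\cG_2^u\subset\cS^u$, and the bound on the codimension follows from Theorem \ref{thm:main}. For $n=0$ it says that the closure of $\cG_2$ has dimension at most $2g-4$.

For the opposite inequality, consider the smooth projective curves
$$
X_f\colon\ y^2=(x^5-x)f(x),\qquad\deg f=2g-4,
$$
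where the right-hand side is square-free. They have genus $g$. Six of their branch points are fixed and the other $2g-4$ move freely, so they form a family of dimension $2g-4$ in moduli.

The fixed branch points $0,\infty,\pm1,\pm i$ are the vertices of an octahedron. Compose the hyperelliptic map with the quotient by the octahedral group. This gives a map $X_f\to\mathbb P^1$ of degree $48$, whose ramification indices over three points are divisible by $2$, $3$ and $8$ respectively. It is thus a map to the triangle orbifold of type $(2,3,8)$, which has Euler characteristic $-1/24$.

Pulling back the uniformizing representation of this orbifold, we obtain a representation $\pi_1(X_f)\to\mathrm{PSL}_2(\R)$ with Euler number $\pm2$. Its image is infinite because the Euler number is non-zero, and it lifts to $\SL_2(\R)$ because the Euler number is even. Away from the three special fibres, the lift is the pull-back of an irreducible $\SL_2$-local system on $\mathbb P^1\setminus\{0,1,\infty\}$, twisted by a character of order at most two. That local system is rigid and has local monodromies of finite order, so it is of geometric origin \cite{Ka}. Hence every $X_f$ lies in $\cG_2$.
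\end{proof}

\begin{remark}
The proof uses compactness, and it does not exhibit a particular curve in Corollary \ref{cor:B}. We do not show that the image of $\cG_r$ lies in a proper algebraic subvariety of $\cM_{g,n}$. Nor do we settle the finiteness, suggested in \cite{Lam}, of the set of $\SL_2$-local systems of geometric origin with infinite monodromy on an arbitrary fixed projective curve.
\end{remark}

\end{document}
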